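\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\noi}{\noindent}
\newcommand{\Lb}{\Lambda}
\newcommand{\lb}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On computing shortest bases of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

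\begin{abstract}
Let $\Lb$ be a Euclidean lattice of rank $n$. Its successive minima can be
computed in time $2^{O(n)}$. We prove that, under the Exponential Time
Hypothesis, a shortest basis of $\Lb$ cannot be computed in time $2^{o(n^2)}$,
and that the optimal running time for finding a basis of least orthogonality
defect is $2^{n^{2+o(1)}}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Lb$ be a lattice of rank $n$ in a Euclidean space. We call $\|x\|$ the
{\em length} and $N(x)=\|x\|^2$ the {\em norm} of a vector $x$, and we write
$\lb_1\le\dots\le\lb_n$ for the successive minima of $\Lb$, measured as lengths.
Two classical measures for the size of a basis $\cB=(e_1,\dots,e_n)$ of $\Lb$ are
$$\mu(\cB)=\max_i N(e_i)\quad\text{and}\quad \pi(\cB)=N(e_1)\cdots N(e_n)\,.$$
A {\em shortest basis} is one which minimizes $\mu$. Minimizing $\pi$ amounts to
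minimizing the {\em orthogonality defect}, the quotient of $\pi(\cB)^{1/2}$ by the
covolume of $\Lb$. We ask how the time needed to find such bases grows with $n$.
Lattices are given by rational Gram matrices (but see Remark~\ref{rem:input}), and
all running times are stated up to a factor polynomial in the length of the input.

\smallskip

For the neighboring problems, single exponential algorithms are known.
Micciancio \cite{Mi} gave a rank preserving reduction from the problem of finding
independent vectors of lengths $\lb_1,\dots,\lb_n$ to the closest vector problem.
Micciancio and Voulgaris \cite{MV} then solved both problems, as well as the
shortest vector problem, in time $2^{O(n)}$.

These results do not cover bases, because independent vectors which realize the
successive minima may generate a proper sublattice. A lattice may be generated by
its minimal vectors and have no basis of minimal vectors (Conway and Sloane
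\cite{CS}; see also Martinet and Sch\"urmann \cite{MS}). It may also happen that
no shortest basis contains a minimal vector (Hadassi and Regavim, in the appendix
of \cite{Re}; Eisenberg, Rot and Safra \cite{ERS}). Bl\"omer and Seifert \cite{BS}
proved that the shortest basis problem is NP-hard. Bennett \cite{Be} minimized the
orthogonality defect in polynomial time for each fixed rank, by cutting the
lattice at the large gaps between its successive minima and enumerating bases of
the pieces. To our knowledge it has remained open whether either problem can be
solved in time $2^{O(n)}$, or reduced to the closest vector problem without
increasing the rank.

\smallskip

We answer both questions in the negative under the {\em Exponential Time
Hypothesis} (ETH). This asserts that, for some $c>0$, 3-SAT on $v$ variables cannot
be decided in time $2^{cv}$. By \cite{IPZ}, it implies that 3-SAT with $M$ clauses
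cannot be decided in time $2^{o(M)}$. Some hypothesis is needed, since both
problems can be solved in polynomial time if $\mathrm P=\mathrm{NP}$.

\begin{theorem}\label{thm:max}
Assume ETH. Then no algorithm decides in time $2^{o(n^2)}$ whether a lattice of
rank $n$ has a basis $\cB$ with $\mu(\cB)\le1$. This remains true for lattices with
$\lb_n/\lb_1\le n^{C}$, where $C$ is a suitable absolute constant.
\end{theorem}

On the latter class of lattices, exhaustive search takes time $2^{O(n^2\log n)}$.
It is thus optimal up to the factor $\log n$ in the exponent. For the
orthogonality defect we obtain nearly matching bounds on the class of all lattices.

\begin{theorem}\label{thm:defect}
{\rm(1)} A basis of least orthogonality defect of a lattice of rank $n$ can be
computed in time $2^{O(n^2\log n)}$.

{\rm(2)} Assume ETH. Then no algorithm computes such a basis in time
$2^{O(n^2/\log^7 n)}$. The same lower bound holds for bases which minimize the sum
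of the lengths, or the sum of the norms.
\end{theorem}

Answering oracle calls with the algorithms of \cite{MV}, we deduce:

\begin{corol}\label{cor:oracle}
Assume ETH. Then a shortest basis cannot be computed in time $2^{o(n^2)}$ even with
oracles for shortest vectors, closest vectors and successive minima in lattices of
rank $o(n^2)$. In particular, the shortest basis problem has no rank preserving
polynomial time reduction to any of these problems.
\end{corol}

To prove Theorem~\ref{thm:max}, we encode a formula with $M$ clauses in a lattice
of rank $n=O(\sqrt M)$. A positive proportion of the basis vectors carry on the
order of $n$ Boolean variables each. The only link between these vectors is the
condition that they generate a sublattice of index $1$. We show that this single
condition can check on the order of $n^2$ equations at once.

\smallskip\noi
Section~\ref{sec:upper} contains the upper bounds.

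\smallskip\noi
In Section~\ref{sec:generators}, we construct lattices of rank $r-1$ generated by
$r$ short vectors, none of which can be omitted.

\smallskip\noi
In Section~\ref{sec:patterns}, we glue $m$ such lattices to $\Z^m$. Short bases of
the result correspond to unimodular matrices of order $m$ with restricted entries.

\smallskip\noi
In Section~\ref{sec:traces}, we express the vanishing of a trace by the existence
of such a matrix.

\smallskip\noi
In Section~\ref{sec:sat}, we express satisfiability by a trace, which completes
the proofs.

\section{Bounds and an algorithm}\label{sec:upper}

We use three known results. First, $\Lb$ has a basis with
\begin{equation}\label{eq:mahler}
\|e_i\|\le\max(1,i/2)\,\lb_i\le n\lb_i\qquad(1\le i\le n)\,;
\end{equation}
see \cite[Chapter~V]{Ca}. Second, Henk \cite{He} proved that for all $\rho>0$,
\begin{equation}\label{eq:henk}
\abs{\{x\in\Lb\mid \|x\|\le\rho\}}\le 2^{n-1}\prod_{j=1}^n(1+2\rho/\lb_j)\,.
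\end{equation}
Third, the successive minima, a closest vector to a given point, and the Voronoi
vectors (those which define the facets of the Voronoi cell) can be computed in time
$2^{O(n)}$; see \cite{Mi,MV}. Every non-zero lattice vector can be shortened by
subtracting a Voronoi vector. Hence a graph search lists the lattice points of a
ball centered at $0$ in time $2^{O(n)}$ per point.

By \eqref{eq:mahler} and \eqref{eq:henk}, testing all $n$-tuples of vectors of
length at most $n\lb_n$ yields a shortest basis in time $(n\lb_n/\lb_1)^{O(n^2)}$.
This is the exhaustive search mentioned in the introduction. For the orthogonality
defect, the dependence on $\lb_n/\lb_1$ can be removed by working with projections,
as in \cite{Be}. We project after each basis vector.

Call a sequence $t_1,\dots,t_n\in\{1,2,4,\dots\}$ a {\em profile} if
$t_1\cdots t_n\le(2n)^n$ and if the numbers $R_i=t_i\lb_i$ satisfy $R_j\le2R_i$ for
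$j<i$. There are $n^{O(n)}$ profiles.

\begin{lemma}\label{lem:count}
Fix a profile, and let $f_1,\dots,f_{i-1}\in\Lb$ be independent vectors with
$\|f_j\|\le R_j$. The projection of $\Lb$ orthogonally to $f_1,\dots,f_{i-1}$ has
at most $(20n^2t_i)^n$ vectors of length at most $R_i$.
\end{lemma}

\begin{proof}
Each such vector has a preimage in $\Lb$ of length at most
$R_i+\frac12\sum_{j<i}R_j\le nR_i$. Adding the vectors $\sum_{j<i}k_jf_j$ with
integers $0\le k_j\le R_i/R_j$, we obtain at least $\prod_{j<i}R_i/R_j$ preimages
of length at most $2nR_i$. Now apply \eqref{eq:henk} with $\rho=2nR_i$. The factor
of index $j$ is at most $5nR_i/\lb_j=5nt_jR_i/R_j$ if $j<i$, and at most $5nt_i$ if
$j\ge i$. So the number we want is at most $(10n)^n\,t_1\cdots t_{i-1}\,t_i^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}\,{\rm(1)}]
For each profile we explore the following tree, whose root is the empty sequence.
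At a node $(f_1,\dots,f_{i-1})$ with $i\le n$, list the non-zero vectors counted in
Lemma~\ref{lem:count}. For each of them compute a shortest preimage $f_i\in\Lb$,
which is a closest vector problem, and make $(f_1,\dots,f_i)$ a child if
$\|f_i\|\le R_i$. Among all nodes which are bases of $\Lb$, return one with least
$\pi$. Each level of a tree has at most $\prod_i(20n^2t_i)^n\le(40n^3)^{n^2}$
nodes, whence the running time.

Let $(e_1,\dots,e_n)$ be a basis minimizing $\pi$, ordered by increasing length, so
that $\|e_i\|\ge\lb_i$. Choose $t_i\in\{1,2,4,\dots\}$ with
$\|e_i\|\le t_i\lb_i<2\|e_i\|$. Comparison with the basis in \eqref{eq:mahler}
shows that this is a profile. In its tree, select at step $i$ the projection of
$e_i$. By induction, $\la f_1,\dots,f_i\ra=\la e_1,\dots,e_i\ra$ and
$\|f_i\|\le\|e_i\|$, where the brackets denote the span over $\Z$. So an optimal
basis is found.
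\end{proof}

\section{Lattices needing an extra generator}\label{sec:generators}

We want $r$ short vectors which satisfy a single relation, with no coefficient
equal to $\pm1$. Relations of this kind underlie the examples of \cite{CS,MS}, and
repeated coefficients are used in \cite{ERS} to exclude further short vectors. We
need a version with several primes and with adjustable norms.

Fix $s\ge2$. Let $p_1=2,\dots,p_s$ be the first $s$ primes, let $P$ be their
product, and let $\ell=\lceil\log_2p_s\rceil$. Set
$$J=\{1,\dots,s\}\times\{0,\dots,\ell\}\times\Z/100\Z\,,\qquad
r=\abs J=100\,s\,(\ell+1)\,.$$
We say that $j=(\sigma,\kappa,\nu)\in J$ has {\em type} $\sigma$, and we put
$a_j=2^\kappa P/p_\sigma$. The vector $a=(a_j)\in\Z^J$ is primitive, every $a_j$ is
at least $2$, and $p_\sigma$ divides $a_j$ whenever $j$ is not of type $\sigma$.
Consider
$$L=\Z^J/\Z a\ \subset\ V=\R^J/\R a\,,$$
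and let $g_j\in L$ be the images of the unit vectors. The $2r$ vectors $\pm g_j$
are distinct and non-zero. We have
\begin{equation}\label{eq:index}
L/\la g_{j'}\mid j'\ne j\ra\simeq\Z/a_j\Z\ne0\qquad\text{for all }j\in J\,.
\end{equation}
We first equip $V$ with the positive definite quadratic form
$$N_0(x)=\min_{t\in\R}\ \sum_j(x_j-ta_j)^2\,.$$

\begin{lemma}\label{lem:gap}
If $x\in L$ and $N_0(x)<3/2$, then $x=0$ or $x=\pm g_j$ for some $j$.
\end{lemma}

\begin{proof}
Represent $x$ in $\Z^J$, and choose $t$ with $\sum_j(x_j-ta_j)^2<3/2$. Write
$\abs y_\Z$ for the distance from $y$ to $\Z$. Each coefficient occurs at least
$100$ times in $a$, so $\abs{ta_j}_\Z<1/8$ for all $j$.

We have $\abs{2y}_\Z=2\abs y_\Z$ when $\abs y_\Z<1/8$. Applying this $\ell$ times,
we find integers $z_\sigma$ with $\abs{tP/p_\sigma-z_\sigma}<2^{-\ell}/8$. The
integers $p_\sigma z_\sigma$ all lie within $1/8$ of $tP$. Hence they are equal,
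and their common value is $zP$ for some $z\in\Z$. Replacing $(x,t)$ by
$(x-za,t-z)$, we may assume that all $z_\sigma$ vanish. Then $\abs{ta_j}<1/8$ for
all $j$, so that $(7/8)^2\sum_jx_j^2<3/2$. This gives $\sum_jx_j^2\le1$.
\end{proof}

\begin{prop}\label{prop:norms}
Given rational numbers $n_j\in[0.99,1]$, $j\in J$, one can compute in polynomial
time a positive definite rational quadratic form $N$ on $V$ such that $N(g_j)=n_j$
for all $j$, and $N(x)\ge1.44$ for all $x\in L$ other than $0$ and the $\pm g_j$.
\end{prop}

\begin{proof}
We have $N_0(g_j)=1-a_j^2/\sum_{j'}a_{j'}^2\in[0.99,1]$. Let $j+1$ and $j+2$ denote
the shifts of $j$ in its last component, and put
$$N(x)=N_0(x)+\sum_j\bigl(n_j-N_0(g_j)\bigr)(x_j-x_{j+1})(x_j-x_{j+2})\,.$$
This is well defined on $V$ because $a_j=a_{j+1}$, and $N(g_j)=n_j$. Choose the
representative of $x$ with $\sum_jx_j^2=N_0(x)$. The Cauchy--Schwarz inequality
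gives $\abs{N(x)-N_0(x)}\le0.01\cdot4N_0(x)$. Thus $N\ge0.96\,N_0$, and
Lemma~\ref{lem:gap} applies.
\end{proof}

\section{Short bases and unimodular matrices}\label{sec:patterns}

We keep the notation of Section~\ref{sec:generators} and set $b=P/(2p_s)$. Thus
$b=1$ if $s=2$. We single out the indices $\alpha=(s,0,0)$ and $\beta=(1,0,0)$, for
which
$$a_\alpha=2b\quad\text{and}\quad a_\beta\ge3b\,.$$
For $S\subset\{1,\dots,m\}$, we regard $\Z^S$ and $\{\pm1\}^S$ as subsets of $\Z^m$,
extending vectors by zeros. A dot denotes the standard scalar product on $\R^m$.

\begin{defi}\label{def:pattern}
A {\em pattern} $\cP$ of {\em order} $m$ and {\em step} $b$ consists of:
\begin{itemize}
\item an integral $m\times m$ matrix with rows $c_1,\dots,c_m$ and entries in
$[-b,b]$;
\item a set of {\em free rows}, a set $F$ of {\em free columns}, and an integer
$R\ge1$;
\item for each row $i$, a set $S_i$ of non-free columns on which $c_i$ vanishes,
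empty if the row is free, and a vector $\g_i\in\Z^{S_i}$.
\end{itemize}
A {\em completion} of $\cP$ is a matrix whose $i$-th row is of the form
\begin{align*}
&c_i+2bz\,,&&z\in\Z^F,\ z\cdot z\le R^2,&&\text{if row $i$ is free,}\\
&c_i+bx\,,&&x\in\{\pm1\}^{S_i},\ \g_i\cdot x\le0,&&\text{otherwise.}
\end{align*}
The pattern is {\em solvable} if it has a completion of determinant $\pm1$. It is
{\em simple} if it has no free rows or columns, $R=1$, and all $\g_i$ are zero.
\end{defi}

We attach to $\cP$ a lattice $\Lb_\cP$. Set
$$\vp=\frac1{100m}\,,\qquad \eta=\frac1{2R^2}\,,\qquad
\delta=\frac{\eta}{4\,(1+\max_i\sum_l\abs{\g_{il}})}\,,$$
and equip $\R^m$ with the norm
$$N(u)=\vp\sum_{l\notin F}u_l^2+\vp\eta\sum_{l\in F}u_l^2\,.$$
Let $\mathbf 1_S$ denote the indicator vector of $S$. For $1\le i\le m$ and
$j\in J$, define $u_{ij}\in\R^m$ by
$$u_{i\alpha}=\tfrac12\mathbf 1_{S_i}+\delta\g_i\,,\qquad
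u_{i\beta}=\frac{c_i-2b\delta\g_i}{a_\beta}\,,\qquad
u_{ij}=0\ \text{ if }j\ne\alpha,\beta\,.$$
These vectors satisfy
\begin{equation}\label{eq:glue}
\sum_ja_ju_{ij}=c_i+b\,\mathbf 1_{S_i}\in\Z^m\,.
\end{equation}
Put $T_{ij}=N(u_{ij})$ for $j\ne\alpha$, and
$$T_{i\alpha}=\begin{cases}\vp/2&\text{if row $i$ is free,}\\
\vp\,(\abs{S_i}/4+\delta^2\g_i\cdot\g_i)&\text{otherwise.}\end{cases}$$
In all cases $0\le T_{ij}\le\vp m=0.01$. For each $i$, take a copy $L_i\subset V_i$
of $L\subset V$, with generators $g_{ij}$, and give it the form of
Proposition~\ref{prop:norms} for which $N(g_{ij})=1-T_{ij}$. We define
$$\Lb_\cP=\la\,\Z^m,\ g_{ij}+u_{ij}\ (1\le i\le m,\ j\in J)\,\ra
\ \subset\ V_1\perp\dots\perp V_m\perp\R^m\,.$$
The orthogonal projection maps $\Lb_\cP$ onto $L^m=L_1\perp\dots\perp L_m$. The
relations between the $g_{ij}$ are generated by the $m$ relations
$\sum_ja_jg_{ij}=0$, so the kernel is $\Z^m$ by \eqref{eq:glue}. Hence $\Lb_\cP$ is
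a lattice of rank
$$n=m(r-1)+m=mr\,,$$
which is exactly the number of the $g_{ij}$. A Gram matrix can be computed in time
polynomial in $r$ and the bit length of $\cP$. Non-zero vectors have norm at least
$\vp\eta$, and the given generators have norm at most $2$. Therefore
\begin{equation}\label{eq:ratio}
\lb_n/\lb_1\le20R\sqrt m\,.
\end{equation}

Call a vector of $\Lb_\cP$ {\em long} if its projection is neither $0$ nor one of
the $\pm g_{ij}$. Such a vector has norm at least $1.44$, by
Proposition~\ref{prop:norms} and since $2\cdot0.99>1.44$. The vectors which project
to $g_{ij}$ are its {\em lifts} $g_{ij}+u$, with $u\in u_{ij}+\Z^m$.

\begin{lemma}\label{lem:lifts}
The lifts $g_{ij}+u$ of norm at most $1$ are given by:
\begin{enumerate}
\item $u=u_{ij}$, if $j\ne\alpha$;
\item $u=z\in\Z^F$ with $z\cdot z\le R^2$, if $j=\alpha$ and row $i$ is free;
\item $u=\frac12x+\delta\g_i$ with $x\in\{\pm1\}^{S_i}$ and $\g_i\cdot x\le0$, if
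$j=\alpha$ and row $i$ is not free.
\end{enumerate}
If $\cP$ is simple, no lift has norm less than $1$.
\end{lemma}

\begin{proof}
The condition is $N(u)\le T_{ij}$. If $j\ne\alpha$, the coordinates of $u_{ij}$ lie
in $[-1/3,1/3]$, so $u_{ij}$ is the unique shortest vector of its coset. In
case (2) the coset is $\Z^m$, and the claim follows from the choice of $\eta$.

In case (3), write $u=y+\delta\g_i$ with $y\in\frac12\mathbf 1_{S_i}+\Z^m$. Then
$$\frac{N(u)-T_{i\alpha}}\vp=
\sum_{l\in S_i}\bigl(y_l^2-\tfrac14+2\delta\g_{il}y_l\bigr)
+\sum_{l\notin S_i\cup F}y_l^2+\eta\sum_{l\in F}y_l^2\,.$$
If $y=x/2$ with $x\in\{\pm1\}^{S_i}$, this equals $\delta\,\g_i\cdot x$. In general,
the term of index $l\in S_i$ is at least $-\delta\abs{\g_{il}}$, and it is at least
$1-\delta\abs{\g_{il}}$ if $\abs{y_l}\ge3/2$. So for any other $y$ the right hand
side is at least $\eta-\delta\sum_l\abs{\g_{il}}>0$. This proves (3), and the last
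assertion follows by taking $\g_i=0$.
\end{proof}

\begin{prop}\label{prop:max}
The pattern $\cP$ is solvable if and only if $\Lb_\cP$ has a basis $\cB$ with
$\mu(\cB)\le1$. Up to signs, such a basis consists of one lift of each $g_{ij}$.
\end{prop}

\begin{proof}
If $\mu(\cB)\le1$, then $\cB$ contains no long vector. Its projection generates
$L^m$, so by \eqref{eq:index} it contains each $g_{ij}$ up to sign. Since $\cB$ has
$mr$ elements, the second assertion follows.

Now choose one lift $g_{ij}+u'_{ij}$ of each $g_{ij}$. These $n$ vectors generate a
subgroup which projects onto $L^m$, and whose intersection with $\Z^m$ is generated
by the vectors $w_i=\sum_ja_ju'_{ij}$, $1\le i\le m$. So they form a basis of
$\Lb_\cP$ if and only if $\det(w_1,\dots,w_m)=\pm1$. By Lemma~\ref{lem:lifts}, the
matrices with rows $w_i$ which arise from lifts of norm at most $1$ are exactly the
completions of $\cP$.
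\end{proof}

When minimizing $\pi$, it could be profitable to include some of the very short
vectors of $\Z^m$ in a basis. The $s$ primes prevent this: each such vector forces
$s-1$ long ones.

\begin{prop}\label{prop:product}
Let $\cP$ be simple, and suppose that $1.44^{s-1}>100m$. If $\cP$ is solvable, then
$\Lb_\cP$ has a basis of vectors of norm $1$. Otherwise $\pi(\cB)>1$ for every
basis $\cB$ of $\Lb_\cP$.
\end{prop}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:max} and
Lemma~\ref{lem:lifts}. Suppose that $\cP$ is not solvable, and let $\cB$ be a basis.
Let $K$ be the set of pairs $(i,j)$ such that no vector of $\cB$ projects to
$\pm g_{ij}$. If $K$ is empty, then all vectors of $\cB$ are lifts up to sign. Their
norms are at least $1$, and not all equal to $1$ by Proposition~\ref{prop:max}.

Assume that $K$ is not empty. For each $(i,j)\notin K$, set aside one vector of
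$\cB$ projecting to $\pm g_{ij}$; its norm is at least $1$. Of the $\abs K$
remaining vectors, say that $v$ are long and $w$ are not. The group
$$G=L^m/\la g_{ij}\mid(i,j)\notin K\ra$$
is generated by the images of the $v$ long vectors. It also has a presentation with
the generators $g_{ij}$, $(i,j)\in K$, and with one relation
$\sum_{j:(i,j)\in K}a_jg_{ij}=0$ for each $i$. Let $k_\sigma$ be the number of pairs
$(i,j)\in K$ with $j$ of type $\sigma$. At most $k_\sigma$ of the relations are
non-zero modulo $p_\sigma$, so
$$v\ge\dim_{\F_{p_\sigma}}G/p_\sigma G\ge\abs K-k_\sigma\,,$$
that is, $w\le k_\sigma$. Summing over $\sigma$, we get $sw\le\abs K=v+w$. Thus
$v\ge(s-1)w$ and $v\ge1$. As $F$ is empty, every non-zero vector has norm at least
$\vp$. Hence $\pi(\cB)\ge1.44^v\vp^w>1$.
\end{proof}

\section{Determinants and traces}\label{sec:traces}

In this section $h\ge2$, and $I$ denotes the identity matrix of order $h$.

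\begin{lemma}\label{lem:trace}
Let $p\ge3$ and $q>0$ be integers with $p\mid q\mid p^2$. Let $Z$ be an integral
$h\times h$ matrix with entries in $[-2h^3,2h^3]$, such that $\abs{\Tr Z}<q/p$.
\begin{enumerate}
\item If $\det(I+pZ+qW)=\pm1$ for some integral matrix $W$, then $\Tr Z=0$.
\item If $\Tr Z=0$, then $\det(I+pZ+qW)=1$ for some integral matrix $W$ whose
entries have absolute value at most $112p^3h^{11}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The determinant is congruent to $1+p\Tr Z$ modulo $q$. It is not $-1$ since
$p\ge3$. Hence $q/p$ divides $\Tr Z$.

(2) Let $Z_1$ be the matrix whose $i$-th row has all its entries equal to $Z_{ii}$.
Then $Z_1^2=(\Tr Z)Z_1=0$. The matrix $Z-Z_1$ has zero diagonal, so it is a sum
$Z_2+Z_3$ of two strictly triangular matrices. The three matrices $Z_i$ are
nilpotent, so $(I+pZ_1)(I+pZ_2)(I+pZ_3)$ has determinant $1$. This product equals
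$I+pZ+qW$, where
$$qW=p^2(Z_1Z_2+Z_1Z_3+Z_2Z_3)+p^3Z_1Z_2Z_3\,.$$
The matrix $W$ is integral because $q\mid p^2$. The entries of the $Z_i$ are bounded
by $4h^3$, hence those of $qW$ by $48p^2h^7+64p^3h^{11}$.
\end{proof}

Large numbers such as $p$ and $q$ cannot be entries of a pattern. We produce them
as products, using the block form of a construction of Valiant \cite{Va}.

\begin{lemma}\label{lem:blocks}
Let $B_{\nu,1},\dots,B_{\nu,l_\nu}$ be $h\times h$ matrices, for $\nu$ in a finite
set. Then
$$\det\Bigl(I+\sum_\nu B_{\nu,1}\cdots B_{\nu,l_\nu}\Bigr)$$
is the determinant of a block matrix of order $h\,(1+\sum_\nu(l_\nu+1))$, whose
layout depends only on the $l_\nu$. Each $B_{\nu,i}$ occupies one block, no two of
them share a block row or a block column, and all other blocks are $0$ or $\pm I$.
\end{lemma}

\begin{proof}
Index the block rows and columns by $0$ and the pairs $(\nu,i)$, $0\le i\le l_\nu$.
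Put $I$ on the diagonal and at the positions $(0,(\nu,0))$. Put $B_{\nu,i}$ at
$((\nu,i-1),(\nu,i))$, and $(-1)^{l_\nu+1}I$ at $((\nu,l_\nu),0)$. Deleting block
row and block column $0$ leaves a unipotent triangular matrix, whose inverse has
the block $(-1)^{l_\nu}B_{\nu,1}\cdots B_{\nu,l_\nu}$ at $((\nu,0),(\nu,l_\nu))$.
Now take the Schur complement.
\end{proof}

\begin{defi}\label{def:trace}
A {\em sign family} of order $h$ is given by sets $S_i\subset\{1,\dots,h\}$ and
vectors $\g_i\in\Z^{S_i}$, $1\le i\le h$. It consists of the matrices whose rows
$x_i$ satisfy $x_i\in\{\pm1\}^{S_i}$ and $\g_i\cdot x_i\le0$. A {\em trace equation}
of order $h$ is an equation
$$\Tr(AXBY)=\tau\,,\qquad X\in\cX,\ Y\in\cY\,,$$
where $\cX,\cY$ are sign families, $A,B$ are $h\times h$ matrices with entries in
$\{0,\pm1\}$, and $0\le\tau\le h^2$ is an integer. It is {\em simple} if the vectors
$\g_i$ of both families are zero.
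\end{defi}

\begin{prop}\label{prop:trace}
In each of the following cases, one can construct in polynomial time a pattern
which is solvable if and only if a given trace equation of order $h$ has a solution.
\begin{enumerate}
\item If $h$ is a power of $2$: a pattern of step $1$ and order $O(h)$, with
$R=112h^{27}$.
\item If the equation is simple and $b\ge2h^2$: a simple pattern of step $b$ and
order $O(h\log b)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the $h\times h$ matrix of ones, and let $D$ have $\tau$ entries equal to
$1$ and all others zero. The matrix $Z=AXBY-DU$ has entries in $[-2h^3,2h^3]$, and
$$\Tr Z=\Tr(AXBY)-\tau\,,\qquad\abs{\Tr Z}\le h^4+h^2<2h^4\,.$$

(1) Take $p=h^5$ and $q=2h^9$, so that Lemma~\ref{lem:trace} applies. Let $H$ be
Sylvester's Hadamard matrix of order $h$. Its entries are $\pm1$, and $H^2=hI$. Thus
$$I+pZ+qW=I+H^{10}AXBY+H^{10}(-D)U+H^{18}(2W)\,.$$
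Apply Lemma~\ref{lem:blocks}, counting each $H$ as a factor. Declare the rows and
columns of the block $2W$ to be free, and give the rows of the blocks $X$ and $Y$
the sets $S_i$ and the vectors $\g_i$ of $\cX$ and $\cY$. All other blocks are
fixed, with entries in $\{0,\pm1\}$. The completions of this pattern correspond to
the choices of $X\in\cX$, of $Y\in\cY$, and of an integral matrix $W$ with rows of
length at most $R=h\cdot112p^3h^{11}$. We conclude by Lemma~\ref{lem:trace}.

(2) Take $p=2b^2$ and $q=2b^4$, so that Lemma~\ref{lem:trace} applies again. Let $e$
be the least integer with $2^e>112p^3h^{11}$; then $2^e=b^{O(1)}$. When
$W_0,\dots,W_e$ run through the matrices with entries $\pm1$, the matrix
$W=\frac12\bigl(U+\sum_\kappa2^\kappa W_\kappa\bigr)$ runs through the integral
matrices with entries in $(-2^e,2^e]$. We have
\begin{multline*}
I+pZ+qW=I+(2A)(bX)B(bY)+(-2D)(bI)(bU)\\
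+(bI)^3(bU)+\sum_{\kappa=0}^e2^\kappa(bI)^3(bW_\kappa)\,.
\end{multline*}
Write each $2^\kappa$ as a product of $O(1)$ scalar matrices with entries at most
$b$. Then Lemma~\ref{lem:blocks} gives a simple pattern of order $O(h\log b)$, whose
variable blocks are $bX$, $bY$ and the $bW_\kappa$. We conclude as before.
\end{proof}

\section{Encoding satisfiability}\label{sec:sat}

We start from the {\em not-all-equal problem}: given $M$ triples of variables, with
repetitions allowed, assign values $\pm1$ to the variables so that no triple is
constant. We recall the standard reduction from 3-SAT. Take a variable for each
literal, and a variable $f$ which stands for the value ``false''. Take a triple
$(x,x,\bar x)$ for each pair of opposite literals. For each clause
$l_1\vee l_2\vee l_3$, take new variables $y,\bar y$ and the triples $(y,y,\bar y)$,
$(l_1,l_2,y)$ and $(\bar y,l_3,f)$. These three triples can be made non-constant
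if and only if some $l_i$ differs from $f$. So under ETH the not-all-equal problem
cannot be decided in time $2^{o(M)}$.

Let $\Omega$ be the set of the $3M$ positions in the triples. Let $\rho_1$ and
$\rho_2$ be permutations of $\Omega$ whose cycles are, respectively, the triples and
the sets of occurrences of the variables. A {\em solution} is then a map
$x:\Omega\to\{\pm1\}$ which is constant on no cycle of $\rho_1$ and on every cycle
of $\rho_2$.

\subsection{The longest basis vector}

We first arrange the problem on a square array, by a greedy grouping of a kind
familiar from other lower bounds under ETH (compare \cite{Cy}).

\begin{lemma}\label{lem:grid}
One can compute in polynomial time a power $k=O(\sqrt M)$ of $2$ and vectors
$\xi_1,\dots,\xi_k,\zeta_1,\dots,\zeta_k\in\Z^k$ with the following property. A
solution exists if and only if there is a $k\times k$ matrix with entries $\pm1$
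whose $i$-th row is orthogonal to $\xi_i$, and whose $i$-th column is orthogonal to
$\zeta_i$, for all $i$.
\end{lemma}

\begin{proof}
Consider the equations $x(c)=x(\rho_2c)$ for $\rho_2c\ne c$, and for each triple
$\{c,c',c''\}$ an equation $x(c)+x(c')+x(c'')+y=0$ with a new unknown $y$. This
system in $4M$ unknowns can be satisfied with values $\pm1$ if and only if a
solution exists. Each equation has at most four unknowns, and each unknown occurs
in at most three equations.

Color the unknowns greedily with $10$ colors, so that the unknowns of any one
equation have distinct colors. Split the color classes into $O(\sqrt M)$ sets of
size at most $\lceil\sqrt M\rceil$, called {\em columns}. Say that two equations
conflict if they involve unknowns from a common column. An equation conflicts with
at most $12\lceil\sqrt M\rceil$ others. So a second greedy coloring splits the
equations into $O(\sqrt M)$ sets without conflicts, called {\em rows}. Let $k$ be
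the least power of $2$ which bounds the numbers of rows and of columns.

To an occurrence of an unknown in an equation, assign the cell which lies in the
row of the equation and in the column of the unknown. Distinct occurrences get
distinct cells. Indeed, two occurrences with the same cell belong to the same
equation, since rows have no conflicts, and then to the same unknown, by the first
coloring. Write each equation in terms of its own cells, and add equations saying
that the cells of any one unknown have equal entries.

Each equation of the new system involves a single row or a single column. It has
the form $\phi=0$, where $\phi$ is an integral linear form with $\abs\phi\le4$ on
sign vectors. The equations $\phi_0=0,\phi_1=0,\dots$ of one row, or of one column,
are therefore equivalent to the single equation $\sum_\kappa5^\kappa\phi_\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
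Let $k$, $\xi_i$ and $\zeta_i$ be as in Lemma~\ref{lem:grid}. Put $h=2k$,
$\tau=h^2$, and
$$A=B=\begin{pmatrix}I_k&I_k\\I_k&I_k\end{pmatrix},\qquad
X=\diag(X_1,X_2)\,,\qquad Y=\diag(Y_1,Y_2)\,,$$
where $X_1,X_2,Y_1,Y_2$ are $k\times k$ matrices with entries $\pm1$. To the $i$-th
rows of these four matrices attach the inequalities given by the vectors
$\xi_i,-\xi_i,\zeta_i,-\zeta_i$, respectively. We have
$$\Tr(AXBY)=\sum_{i,j=1}^2\Tr(X_iY_j)\le4k^2=\tau\,,$$
with equality if and only if $X_1=X_2=Y_1^{\top}=Y_2^{\top}$. In that case the
inequalities say precisely that $X_1$ is a matrix as in Lemma~\ref{lem:grid}. So this
trace equation can be solved if and only if a solution exists.

Apply Proposition~\ref{prop:trace}\,(1), and then Proposition~\ref{prop:max} with
$s=2$, $b=1$ and $r=600$. In time polynomial in $M$, we obtain a lattice of rank
$n=O(\sqrt M)$ which has a basis with $\mu\le1$ if and only if a solution exists. It
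satisfies $\lb_n/\lb_1\le n^{O(1)}$ by \eqref{eq:ratio}. An algorithm running in
time $2^{o(n^2)}$ would thus decide the not-all-equal problem in time $2^{o(M)}$.
\end{proof}

\subsection{The orthogonality defect}

Proposition~\ref{prop:product} does not allow inequalities on the rows. We replace
them by a routing network, using the following theorem of Bene\v s \cite{Ben} (see
also \cite{Wa}). {\em Every permutation of $\F_2^l$ is a product
$\varphi_{2l-1}\circ\dots\circ\varphi_1$ of permutations, computable in time
polynomial in $2^l$, such that $\varphi_t(c)\in\{c,c+v_t\}$ for all $c$, where $v_t$
is a unit vector depending only on $l$ and $t$.}

\begin{lemma}\label{lem:routing}
Let $k=2^d$ be the least power of $2$ with $k^2\ge3M$. One can compute in polynomial
time a simple trace equation of order $h=4(4d-1)k$ which can be solved if and only
if a solution exists.
\end{lemma}

\begin{proof}
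Embed $\Omega$ in $\F_2^d\times\F_2^d$, viewed as the set of cells of a $k\times k$
matrix, and extend $\rho_1,\rho_2$ by the identity. For a map $x$ from the cells to
$\{\pm1\}$, put
$$\Delta(x)=\abs{\{c\mid x(\rho_1c)=x(c)\}}+\abs{\{c\mid x(\rho_2c)\ne x(c)\}}\,.$$
A cell outside $\Omega$ contributes $1$ to the first term. A triple contributes $3$
to it if it is constant, and $1$ otherwise. So $\Delta(x)\ge k^2-2M$, with equality
if and only if $x$ restricts to a solution.

Let $K=4d-1$, and factor $\rho_i=\varphi_{i,K}\circ\dots\circ\varphi_{i,1}$ as above
for $i=1,2$. Introduce further maps $x_{i,t}$ ($0<t<K$) and $y_{i,t}$
($1\le t\le K$) from the cells to $\{\pm1\}$, and put $x_{i,0}=x_{i,K}=x$. Let
$\omega_{1,1}=-1$, and $\omega_{i,t}=1$ in all other cases. Consider
$$\Phi=\sum_{i=1}^2\sum_{t=1}^K\sum_c\,y_{i,t}(c)\,
\bigl(\omega_{i,t}\,x_{i,t-1}(c)+x_{i,t}(\varphi_{i,t}c)\bigr)\,.$$
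View each of the $4Kk^2$ signed products in $\Phi$ as an edge between two unknowns.
For each $i$ and $c$ there is a path of $2K$ edges from $x(c)$ to $x(\rho_ic)$.
These paths partition the edges and have disjoint interiors. For fixed $x$, the
largest contribution of such a path is $2K$ if $x(\rho_ic)=\omega_{i,1}x(c)$, and
$2K-2$ otherwise. So the maximum of $\Phi$ for fixed $x$ is $4Kk^2-2\Delta(x)$.
Hence $\Phi$ takes the value
$$\tau=4Kk^2-2(k^2-2M)\in[0,h^2]$$
if and only if a solution exists.

It remains to write $\Phi$ as a trace. Split each $y_{i,t}$ into two matrices,
supported on the cells fixed and on the cells moved by $\varphi_{i,t}$. Let
$Y_1,\dots,Y_{4K}$ be the transposes of these matrices. Let $X_1,\dots,X_{4K}$ be
the $2K-1$ matrices $x$ and $x_{i,t}$ ($0<t<K$), followed by zero matrices. A
translation of the cells is a permutation of the rows combined with a permutation
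of the columns. So the part of $\Phi$ which involves both $X_\kappa$ and $Y_\nu$ is
$\Tr(A_{\nu\kappa}X_\kappa B_{\kappa\nu}Y_\nu)$, where $A_{\nu\kappa}$ and
$B_{\kappa\nu}$ are zero or, up to sign, permutation matrices. Then
$\Phi=\Tr(AXBY)$ for $A=(A_{\nu\kappa})$, $B=(B_{\kappa\nu})$, $X=\diag(X_\kappa)$
and $Y=\diag(Y_\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}\,{\rm(2)}]
We may assume that $M$ is large. Take the equation of Lemma~\ref{lem:routing}, of
order $h=O(kd)$, and put $s=10d$. Since $\log p_s=O(\log s)$, both $r$ and $\log b$
are $O(d\log d)$. Moreover $b\ge3^{s-2}\ge2h^2$. So
Proposition~\ref{prop:trace}\,(2) gives a simple pattern $\cP$ of step $b$ and order
$m=O(kd^2\log d)$. As $1.44^{10}>2^5$, we have $1.44^{s-1}>k^5/2>100m$, and
Proposition~\ref{prop:product} applies.

If a solution exists, then $\Lb_\cP$ has a basis of vectors of norm $1$. Otherwise
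every basis has $\pi>1$. By the inequality of arithmetic and geometric means, the
sum of its lengths and the sum of its norms then exceed $n$. So an optimal basis for
any of the three measures tells whether a solution exists. Indeed, if one does,
then an optimal basis has $\pi\le1$, by the same inequality.

The lattice is constructed in time polynomial in $M$, and its rank satisfies
$k\le n=mr=O(kd^3\log^2d)$. Hence
$$\frac{n^2}{\log^7n}=O\Bigl(\frac{k^2\log^4d}d\Bigr)=o(M)\,,$$
which completes the proof.
\end{proof}

\begin{remark}\label{rem:input}
The lower bounds for computing bases which minimize $\mu$ or $\pi$ also hold when
lattices are given by square integral basis matrices. Let $G$ be a Gram matrix of
$\Lb_\cP$, let $D$ be a common denominator of its entries, and put
$\theta=D^{-n}/(8n)$. Diagonalizing $G$ over $\mathbb Q$ and approximating square
roots, we find in polynomial time a rational $n\times n$ matrix $Q$ with
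$(1-\theta)G\le Q^{\top}Q\le(1+\theta)G$ as quadratic forms. For $G$, the values of
$\mu$ and $\pi$ lie in $D^{-n}\Z$. So such a value is at most $1$ if and only if the
corresponding value for $Q^{\top}Q$ is at most $1+D^{-n}/2$. It remains to clear the
denominators of $Q$.
\end{remark}

\begin{remark}\label{rem:open}
The proof of Theorem~\ref{thm:defect}\,(1) does not extend to $\mu$, because the
bound \eqref{eq:mahler} gives no control over the shorter vectors of a shortest
basis. We do not know whether a shortest basis can be found in time
$2^{O(n^2\log n)}$ without any assumption on $\lb_n/\lb_1$.
\end{remark}

\end{document}
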